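\documentclass[12pt]{amsart}
\usepackage{geometry,amssymb,enumitem}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremn}{Theorem}[section]
\newtheorem{lemma}[theoremn]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theoremn]{Definition}
\newtheorem{remark}[theoremn]{Remark}
\newtheorem*{definition*}{Definition}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\LL}{\mathcal L}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\ov}{\overline}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Control of transfer and cohomology]{Glauberman's transfer theorem at the prime 3 and its sharp extension to cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime, let $P$ be a Sylow $p$-subgroup of a finite group $G$, and let $W(P)$ be one of Glauberman's characteristic subgroups $K^\infty(P)$ and $K_\infty(P)$. We first show that $N_G(W(P))$ controls $p$-transfer. Glauberman proved this for $p\geq5$, and it was an open problem whether any characteristic subgroup does so for $p=3$. Secondly, we show that $H^n(G,\Fp)\cong H^n(N_G(W(P)),\Fp)$ whenever $p\geq n+2$, and likewise for saturated fusion systems. The previous bound on $p$ was exponential in $n$. Lastly, we show that for every prime, no choice of characteristic subgroup gives this isomorphism in degree $p-1$.
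\end{abstract}
\maketitle

\section{Introduction}

All groups in this article are finite, and $H^n(G)$ stands for $H^n(G,\Fp)$. Let $p$ be an odd prime and $P\in Syl_p(G)$. By Glauberman's ZJ-theorem \cite{Gl68}, the normalizer of a single characteristic subgroup of $P$ controls fusion if $G$ is $\mathrm{Qd}(p)$-free. K{\i}zmaz \cite{Kiz} extended this to the other Thompson subgroups and to strongly closed subgroups. For arbitrary $G$, these results give criteria for $p$-nilpotency. The underlying question is how much more of an arbitrary group is seen by the normalizer of one characteristic subgroup. The strongest answers concern the following subgroups.

\begin{definition*}[{\cite{Gl71}, \cite[X.8]{HB}}]
Let $P$ be a $p$-group and $X\leq P$. Let $\M(P;X)$ be the set of subgroups of $P$ of class at most $2$ that are normalized by $X$. Let $\M^*(P;X)$ consist of the $B\in\M(P;X)$ with $[B,X]\leq Z(B)$. Let $\M_*(P;X)$ consist of the $B\in \M(P;X)$ such that $[B,D]\leq Z(B)$ whenever
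$$D\in\M(P;B),\qquad D\leq X,\qquad [Z(B),D,D]=1,\qquad [D',B]=1.$$
Set $K_{-1}=P$. For $i\geq0$, set $K_i=\gen{\M_*(P;K_{i-1})}$ if $i$ is even and $K_i=\gen{\M^*(P;K_{i-1})}$ if $i$ is odd. Then $K^\infty(P)$ is the intersection of the $K_i$ with $i$ odd, and $K_\infty(P)$ is generated by the $K_i$ with $i$ even.
\end{definition*}

\noindent\textbf{Theorem (Glauberman \cite{Gl70,Gl71}).} If $p\geq5$ and $W\in\{K^\infty,K_\infty\}$, then $P\cap G'=P\cap N_G(W(P))'$.
\medskip

D\'iaz, Glesser, Mazza and Park \cite{DGMP} carried this over to fusion systems, and Flavell \cite{Fl} has recently reworked the construction, in both cases with control of transfer for $p\geq5$. There is no such theorem for $p=2$, since a Sylow $2$-subgroup of $PSL_2(17)$ is maximal. For $p=3$ it has remained open whether any nontrivial characteristic subgroup controls transfer in all groups; see the discussion after \cite[Theorem 1.18]{Sam}.

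Control of transfer is a statement about $H^1$. In \cite[Question 16.8]{Gl71}, Glauberman asked for a function $f$ such that $H^n(G)\cong H^n(N_G(K_\infty(P)))$ whenever $p\geq f(n)$. Holt showed that one can take $f(2)=11$ (see the introduction of \cite{Miy}), and Miyamoto \cite{Miy} obtained $f(n)=12\cdot6^{n-2}+3$ for $n\geq2$.

We settle the problem for $p=3$ and determine the optimal range in Glauberman's question. We say that $g$ acts \emph{quadratically} on $V$ if $[V,g,g]=1$. The new tool is our first theorem, which passes from quadratic action on abelian normal subgroups to quadratic action on all chief factors.

\begin{theorem}\label{A}
Let $p$ be odd, $Q=O_p(G)$ and $G/Q\cong SL_2(p)$. Suppose that every chief factor of $G$ in $Q$ has order at most $p^3$. Suppose also that some $p$-element $g\in G\setminus Q$ acts quadratically on every abelian subgroup of $Q$ that is normal in $Q\gen g$. Then every chief factor of $G$ in $Q$ has order at most $p^2$.
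\end{theorem}

The assumption on chief factors is automatic when $p=3$. Our main results are the next two theorems.

\begin{theorem}\label{B}
Let $p$ be an odd prime, $G$ be a group, $P\in Syl_p(G)$ and $W\in\{K^\infty,K_\infty\}$. Then $P\cap G'=P\cap N_G(W(P))'$.
\end{theorem}

For a saturated fusion system $\F$ on $P$, write $H^n(\F)$ for the group of $\F$-stable elements of $H^n(P)$.

\begin{theorem}\label{C}
Let $p$ be an odd prime, $\F$ be a saturated fusion system on a $p$-group $P$ and $W\in\{K^\infty,K_\infty\}$. Then $H^n(\F)=H^n(N_\F(W(P)))$ for all $n\leq p-2$. In particular, if $P\in Syl_p(G)$, then restriction $H^n(G)\to H^n(N_G(W(P)))$ is an isomorphism for all $n\leq p-2$.
\end{theorem}

\begin{corollary}\label{D}
Let $p\geq5$, $P\in Syl_p(G)$ and $W\in\{K^\infty,K_\infty\}$. Then the Schur multipliers of $G$ and $N_G(W(P))$ have isomorphic Sylow $p$-subgroups.
\end{corollary}

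\begin{proof}[\textbf{Deduction of Theorem \ref{B} and Corollary \ref{D} from Theorem \ref{C}}]
Let $N=N_G(W(P))$ and $1\leq n\leq p-2$. By transfer, $H_n(N,\mathbb Z_{(p)})\to H_n(G,\mathbb Z_{(p)})$ is a split surjection. If $C$ is its kernel, then $C/pC$ embeds in the kernel of $H_n(N,\Fp)\to H_n(G,\Fp)$, which is zero by Theorem \ref{C}. Thus $C=0$. Now take $n=1$ and $n=2$.
\end{proof}

Our last theorem shows that the range in Theorem \ref{C} is best possible for each prime, whichever characteristic subgroup is used.

\begin{theorem}\label{E}
Let $p$ be any prime and $P$ be a Sylow $p$-subgroup of $SL_{p+1}(p)$. For every nontrivial normal subgroup $W$ of $P$ there is a group $G$ with $P\in Syl_p(G)$ and $H^{p-1}(G)\not\cong H^{p-1}(N_G(W))$.
\end{theorem}

\begin{remark}
The proof of Theorem \ref{C} uses the classification of quadratic pairs (Theorem \ref{pairs}). For $p\geq5$ this is independent of the classification of finite simple groups, but for $p=3$ it is not. Theorems \ref{A} and \ref{E} use neither classification.
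\end{remark}

\section{The proof of Theorem \ref{A}}

Assume the hypotheses of Theorem \ref{A}. Each chief factor of $G$ in $Q$ is the trivial module, the natural module $N$, or $S^2N$. We must exclude $S^2N$.

We first choose a quaternion subgroup $R$ of order $8$ and a $3$-element $w$ that induces an automorphism of order $3$ on it. If $p\geq5$, the Schur--Zassenhaus theorem gives a subgroup $R\gen w\cong SL_2(3)$. If $p=3$, take a conjugate $g'$ of $g$ with $G=Q\gen{g,g'}$, and choose $R$ and $w$ inside $\gen{g,g'}$ by the Frattini argument.

Let $t$ be the involution of $R$, and set $G_0=C_G(t)$ and $Q_0=C_Q(t)$, so that $G=QG_0$. Let $r_1\in R$ have order $4$, and set $r_2=r_1^w$ and $r_3=r_2^w$. Let $\chi_s$ be the linear character of $R$ with kernel $\gen{r_s}$. As an $R$-module, $S^2N=\chi_1\oplus\chi_2\oplus\chi_3$. Every $\Fp R$-module inverted by $t$ is a sum of copies of $N$, and every $R$-invariant bilinear form on $N$ is a multiple of the determinant form $\omega$.

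Abelian sections are written additively, with $M^+=C_M(t)$ and $M^-=[M,t]$. We call a $p$-group $M$ with an action of $R$ \emph{good} if $C_M(t)=C_M(R)$. Goodness is preserved by sections and extensions, and our aim is to show that $Q$ is good. Recall that a $t$-invariant $p$-group is generated by the elements centralized by $t$ and the elements inverted by $t$.

Put $w_0=(-1+\rho)/2$, where $\rho=\pm(r_1+r_2+r_3)$. This is a unit of order $3$ in the quaternion ring $\mathbb Z[\frac12][R]/(t+1)$. We choose the sign so that $w_0$ conjugates $R$ as $w$ does.

\begin{lemma}\label{untwisted}
The element $w$ acts as $w_0$ on $M^-$ in each of the following cases:
\begin{enumerate}[label=(\alph*)]
\item $p\geq5$ and $M$ is an elementary abelian $R\gen w$-invariant section of $Q$;
\item $p=3$ and $M\leq Q$ is an abelian normal subgroup of $G$.
\end{enumerate}
\end{lemma}

\begin{proof}[\textbf{Proof}]
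On $M^-$, the operator $c=ww_0^{-1}$ commutes with $R$, and so has $3$-power order. In (a), $M^-$ is a direct sum of natural modules for $R\gen w$. On each of them $c$ is a scalar of determinant $1$, so $c=1$.

In (b), both $g$ and $g'$ act quadratically on $M$. The ring $\mathbb Z\gen{x,y}/(x^2,y^2)$ has an anti-automorphism $*$ with $x^*=-x$ and $y^*=-y$. For every monomial $a\neq1$, the element $a+a^*$ is zero or a power of the central element $xy+yx$. Moreover, $*$ inverts each element of the group $\gen{1+x,1+y}$. Taking $x=g-1$ and $y=g'-1$, we see that $w+w^{-1}$ commutes with $R$ on $M$. On $M^-$ we have $2(w+w^{-1})=-(c+c^{-1})+(c-c^{-1})\rho$. Commuting this with $r_1$ gives $(c-c^{-1})(r_2+r_3)=0$. As $(r_2+r_3)^2=-2$, we get $c^2=1$, and so $c=1$.
\end{proof}

\begin{lemma}\label{small}
Let $U\cong N$, and let $M$ be a good $\Fp[U\rtimes R]$-module. Then $[M,U,U]=0$.
\end{lemma}

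\begin{proof}[\textbf{Proof}]
Let $I$ be the augmentation ideal of $\Fp U$ and $M_i=MI^i/MI^{i+1}$. It is enough to show that the map $M_0\times U\times U\to M_2$, $(m,u,u')\mapsto[m,u,u']$, is zero. This map is trilinear, $R$-equivariant, and symmetric in $u,u'$. If $m\in M_0^+$, then $[m,U,U]$ is a good quotient of $S^2N$, and so is zero.

Now let $m$ range over an irreducible summand of $M_0^-$, which we identify with $U$. As $M_1$ is good, $[m,u]=\omega(m,u)d$ for some $d\in M_1$. Hence $\omega(m,u)[d,u']=\omega(m,u')[d,u]$. Taking $m=u'$ gives $[d,U]=0$.
\end{proof}

\begin{lemma}\label{linear}
Let $M$ be a good $\Fp G$-module generated by a $G_0$-submodule $\Lambda\leq M^-$ with $[\Lambda,Q_0]=0$. Then $t$ centralizes $[M,Q]$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
Factor out the largest $G$-submodule centralized by $t$. Then $C_M(Q)^+=0$, and we must show that $[M,Q]=0$. If not, let $U$ be a minimal $G$-invariant subgroup of $Z(Q/C_Q(M))$. Then $[\Lambda,U]\neq0$, so $Q_0$ does not cover $U$, and so $U\cong N$. By Lemma \ref{small}, the map $(m,u)\mapsto[m,u]$ is bilinear. In particular $[\Lambda,U]\leq M^+=C_M(R)$.

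Let $m$ lie in an irreducible $R$-submodule of $\Lambda$. The pairing of this submodule with $U$ factors through $\omega$, so some $u\neq1$ in $U$ fixes $m$. Let $q\in Q$ be inverted by $t$. Then $m(q-q^{-1})$ lies in $M^+$, so it is fixed by $R$. It is also fixed by $u$, and hence by $U$. Thus $[m,U](q-q^{-1})=0$, which means that $q$ centralizes $[m,U]$. So does $Q_0$. It follows that $[\Lambda,U]\leq C_M(Q)^+=0$, a contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{A}}]
Suppose that $Q$ is not good. Let $X\leq Q$ be minimal among the normal subgroups of $G$ that are not good. Let $Y$ be the product of the normal subgroups of $G$ properly contained in $X$. Then $Y$ is good and $X/Y\cong S^2N$. Since $g$ is not quadratic on $S^2N$, the group $X$ is nonabelian. Thus $Z=Z(X)\leq Y$. Write $\ov X=X/Z$.

\medskip\noindent\emph{Step 1: the structure of $C_X(t)$.}
Set $Y_0=C_Y(t)$ and $X_0=[C_X(t),R]$. Since $R$ centralizes the normal subgroup $Y_0$ of $C_X(t)$, so does $X_0$. There is no nonzero $R$-invariant alternating form on $\chi_1\oplus\chi_2\oplus\chi_3$, and so $X_0$ is abelian. Coprime action now gives $C_X(t)=X_0\times Y_0$. Choose a basis $x_1$, $x_2=x_1^w$, $x_3=x_2^w$ of $X_0$ such that $x_s$ affords $\chi_s$.

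The group $X_1=\gen{X_0^{G_0}}$ is elementary abelian and central in $C_X(t)$. Write $X_1=X_0\times Y_1$ with $Y_1\leq Y_0$. By minimality, $X=\gen{X_0^G}=\gen{X_1^Q}$. Hence a normal subgroup of $G$ that lies in $X$ and centralizes $X_0$ is contained in $Z$. In particular, $t$ centralizes no nontrivial $G$-invariant subgroup of $\ov Y$.

\medskip\noindent\emph{Step 2: let $\Delta\leq\ov Y$ be elementary abelian, $G_0$-invariant and inverted by $t$. Then:}
\begin{enumerate}[label=(\roman*)]
\item \emph{if $Q_0$ centralizes $\Delta$, then $Q$ centralizes $\Delta$;}
\item \emph{if the preimage of $\Delta$ in $X$ centralizes $X_0$, then $\Delta=1$.}
\end{enumerate}
For (i), let $D=\gen{\Delta^Q}$. Lemma \ref{linear}, applied to $D/\Phi(D)$, gives $[D,Q]\leq C_D(t)\Phi(D)$. Thus $D=\gen{\Delta,C_D(t)}$. As $C_D(t)$ is covered by $Q_0$, we get $D=\Delta\times C_D(t)$. So $\Phi(D)\leq C_D(t)$, and $t$ centralizes $[D,Q]$. By Step 1, $[D,Q]=1$. For (ii), note that $C_\Delta(Q_0)$ is $G$-invariant by (i), and so it is trivial by Step 1.

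\medskip\noindent\emph{Step 3: a family of symmetric forms.}
Let $S=N_Q(\ov X_1)$. Then $Q_0\leq S$, and $S<Q$ since $X$ is nonabelian. Let $T=N_Q(S)>S$. Both $S$ and $T$ are $G_0$-invariant. An element of $S$ inverted by $t$ centralizes $\ov X_1$, because $t$ centralizes $\ov X_1$. So does $C_X(t)$. Thus $\ov X_1$ is central in $\ov{S\cap X}$, and therefore $M=\gen{\ov X_1^{\,T}}$ is elementary abelian.

Commutation in $X$ gives a $TG_0$-equivariant alternating bilinear map $\beta:M\times M\to\Omega_1(Z)$. We omit bars in its arguments. Note that $M^-\leq\ov Y$ and $\beta(M^+,X_1)=0$. For $u\in T$ inverted by $t$, define
$$\lambda_u:X_1\to M^-,\qquad\lambda_u(x)=\ov x^{\,u}-\ov x^{\,u^{-1}}.$$
Let $\LL$ be the span of the $\lambda_u$. It is a $G_0$-module inverted by $t$. It is nonzero, since some such $u$ lies outside $S$. For $\lambda\in\LL$ and $x,x'\in X_1$, set $f_\lambda(x,x')=\beta(\lambda(x),x')\in Z^-$.

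We claim that $f_\lambda$ is symmetric. We may take $\lambda=\lambda_u$. Let $v=\beta(x^u,x')$. Since $\beta(M^+,X_1)=0$, we have
$$v=\tfrac12f_\lambda(x,x'),\qquad v^{u^{-1}}=\beta(x,x'^{\,u^{-1}})=\tfrac12f_\lambda(x',x).$$
So $t$ inverts both $v$ and $v^{u^{-1}}$. This gives $v^u=v^{u^{-1}}$. Hence $u$ fixes $v$, and the claim follows.

Fix an irreducible $G_0$-submodule $\LL_0$ of $\LL$. It is centralized by $Q_0$. Set $\Lambda_s=\{\lambda(x_s)\mid\lambda\in\LL_0\}$ and $\Lambda=\Lambda_1+\Lambda_2+\Lambda_3$. The $\Lambda_s$ are $R$-submodules permuted cyclically by $w$.

\medskip\noindent\emph{Step 4: $w$ acts as $w_0$ on $\Lambda$.}
By Lemma \ref{untwisted}(a), we may assume that $p=3$. Then $G_0=Q_0R\gen w$ and $\LL_0\cong N$.

Let $Q_s=C_Q(r_s)$. By \cite[Theorem 5.3.16]{Gor}, $Q_0$ is the product of $Q_1,Q_2,Q_3$ in any order. The group $Q_1$ normalizes $[C_X(t),r_1]=\gen{x_2,x_3}$ and centralizes $X/Y$. So it centralizes $x_2$ and $x_3$, and similarly for $Q_2$ and $Q_3$.

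The sets $W_{ss'}=\{f_\lambda(x_s,x_{s'})\mid\lambda\in\LL_0\}$ are $R$-submodules of $Z^-$. They are $w$-invariant by Lemma \ref{untwisted}(b). Hence $W_{11}=W_{22}=W_{33}$ and $W_{12}=W_{23}=W_{31}$. Since $Q_1$ centralizes $W_{22}$ and $W_{23}$, it centralizes every $W_{ss'}$. So do $Q_2$ and $Q_3$. Thus
$$f_\lambda(x^c,x'^c)=f_\lambda(x,x')\qquad(x,x'\in X_0,\ c\in Q_0,\ \lambda\in\LL_0).$$
Let $c\in Q_1$ and write $x_1^c=x_1+y$ with $y\in Y_1$. Then $c^{r_2}$ sends $x_1$ to $x_1-y$. We obtain $f_\lambda(y,x_2)=f_\lambda(y,x_3)=0$ and $\pm2f_\lambda(y,x_1)+f_\lambda(y,y)=0$. So $f_\lambda(y,X_0)=0$. By the factorization of $Q_0$, these elements $y$ and their analogues for $Q_2$ and $Q_3$ span $[X_0,Q_0]$. Hence $\beta([\Lambda,Q_0],X_0)=0$. By Step 2(ii) we have $[\Lambda,Q_0]=0$, and then $[\Lambda,Q]=0$ by Step 2(i).

It follows that $\beta(b,\lambda_u(x'))=\beta(b,x')(u-u^{-1})$ for $b\in\Lambda$. So for each $\lambda'\in\LL_0$ there is an endomorphism $\theta$ of $Z$ such that
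$$\beta(\lambda(x),\lambda'(x'))=f_\lambda(x,x')\theta\qquad(\lambda\in\LL_0,\ x,x'\in X_0).$$
The right side is symmetric in $x,x'$. Therefore $\gamma(\lambda,\lambda')=\beta(\lambda(x_1),\lambda'(x_2))$ is alternating in $\lambda,\lambda'$, and so $\gamma(\lambda^r,\lambda'^r)=\gamma(\lambda,\lambda')$ for $r\in R$. On the other hand, $\gamma$ has values in $Z^+=C_Z(R)$, so equivariance gives $\gamma(\lambda^r,\lambda'^r)=\chi_3(r)\gamma(\lambda,\lambda')$. Thus $\gamma=0$, and $\beta(\Lambda_s,\Lambda_{s'})=0$ for $s\neq s'$.

Suppose that $\Lambda=\Lambda_1\oplus\Lambda_2\oplus\Lambda_3\neq0$, and take $0\neq b\in\Lambda_1$. Since $g$ permutes the summands cyclically, the preimage of $\gen{b,b^g,b^{g^2}}$ is an abelian normal subgroup of $Q\gen g$ on which $g$ is not quadratic. This is impossible. As each $\Lambda_s$ is zero or irreducible, each $\Lambda_s$ lies in the sum of the other two. Hence $\beta(\Lambda,\Lambda)=0$. So the preimage of $\Lambda$ is an abelian normal subgroup of $G$, and Lemma \ref{untwisted}(b) applies.

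\medskip\noindent\emph{Step 5: the final contradiction.}
The maps $\sigma_s:\Lambda\to\Omega_1(Z)^-$ given by $\sigma_s(b)=\beta(b,x_s)r_s^{-1}$ are $R$-homomorphisms, and $w$ conjugates $\sigma_s$ to $\sigma_{s+1}$. Since $w$ acts as $w_0$ on both modules, they all equal one map $\sigma$. For $\lambda\in\LL_0$, put $n_s=\sigma(\lambda(x_s))r_s^{-1}$. Then $f_\lambda(x_s,x_{s'})=n_sr_sr_{s'}$. Symmetry gives $n_s=-n_{s'}$ for all $s\neq s'$. So every $n_s$ is zero, and $f_\lambda(X_0,X_0)=0$.

Let $F(x,x')\in\Hom(\LL_0,Z)$ be the map $\lambda\mapsto f_\lambda(x,x')$. Then $F$ is symmetric and $G_0$-equivariant, so it vanishes on $X_0^a\times X_0^a$ for each $a\in G_0$. Write $X_0^a=\{x+\phi(x)\mid x\in X_0\}$ with $\phi:X_0\to Y_1$ linear. For $x=\sum c_sx_s$ we get
$$2\sum_sc_sF(x_s,\phi(x))+F(\phi(x),\phi(x))=0.$$
The four terms afford distinct characters of $R$. So $F(x_s,\phi(x))=0$ whenever $c_s\neq0$, and hence for all $x$. Thus $F(X_0,X_0^a)=0$ for all $a$, and $F(X_1,X_0)=0$. Step 2(ii), applied to $\sum_{\lambda\in\LL_0}\lambda(X_1)$, now gives $\LL_0=0$. This contradiction completes the proof.
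\end{proof}

\section{A minimal counterexample to Theorem \ref{C}}

In this section $p$ is odd and $k$ is an algebraic closure of $\Fp$. Lemmas \ref{sandwich}--\ref{factors} adapt arguments of Glauberman \cite{Gl70,Gl71}; compare also \cite{Fl}.

For $X\leq P$, write $\ell_P(X)=\gen{\M_*(P;X)}$ and $u_P(X)=\gen{\M^*(P;X)}$. Both operations reverse inclusions. Hence $K^\infty(P)$ is the largest subgroup $X$ with $X\leq u_P(\ell_P(X))$, and
$$K_\infty(P)=\ell_P(K^\infty(P)),\qquad K^\infty(P)=u_P(K_\infty(P)).$$
The abelian subgroups of $P$ normalized by $X$ generate $u_P(X)$, and they lie in $\M_*(P;X)$. So $K^\infty(P)$ and $K_\infty(P)$ contain all abelian normal subgroups of $P$. In particular, each contains its centralizer in $P$. Note also that if $X\leq S\leq P$, then $\M_*(S;X)$ consists of the members of $\M_*(P;X)$ that lie in $S$.

\begin{lemma}\label{sandwich}
If $K^\infty(P)K_\infty(P)\leq S\leq P$, then $K^\infty(S)=K^\infty(P)$ and $K_\infty(S)=K_\infty(P)$.
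\end{lemma}

\begin{proof}[\textbf{Proof}]
Let $U=K^\infty(P)$ and $V=K^\infty(S)$. We have $u_S(\ell_S(U))=U$, so $U\leq V$. Then $\ell_P(V)\leq\ell_P(U)\leq S$, so $\ell_P(V)=\ell_S(V)$ and $V\leq u_P(\ell_P(V))$. Thus $V=U$, and the result follows.
\end{proof}

In the next definition and three lemmas, $P\in Syl_p(G)$, $Q=O_p(G)$ and $C_G(Q)\leq Q$.

\begin{definition}
An \emph{obstruction} is a subgroup $A\leq P$ with $A\nleq Q$ of one of two types.
\begin{itemize}
\item Type I: $A=K^\infty(P)$, and $K_\infty(P)\leq Q$.
\item Type II: $A\in\M_*(P;K^\infty(Q))$, and either $A$ is abelian or $Z(A)\leq Q$.
\end{itemize}
\end{definition}

\begin{lemma}\label{exists}
If $K^\infty(P)$ or $K_\infty(P)$ is not normal in $G$, then an obstruction exists. If $A$ is an obstruction and $QA\leq S\leq P$, then $K^\infty(S)K_\infty(S)\nleq Q$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
If some $A\in\M_*(P;K^\infty(Q))$ is not in $Q$, then $A$ or $Z(A)$ has type II. Otherwise $\ell_P(K^\infty(Q))=K_\infty(Q)$. Then $K^\infty(Q)\leq K^\infty(P)$, and so $K_\infty(P)\leq Q$. By Lemma \ref{sandwich}, $K^\infty(P)$ has type I.

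In the second statement, $K^\infty(S)=A$ if $A$ has type I. Let $A$ have type II, and suppose that $K^\infty(S)K_\infty(S)\leq Q$. Then $K^\infty(S)=K^\infty(Q)$, which gives the contradiction $A\leq K_\infty(S)\leq Q$.
\end{proof}

\begin{lemma}\label{action}
Let $A$ be an obstruction, $QA\leq G^*\leq G$ and $O=O_p(G^*)$. Suppose that $O\leq P$ and $A\nleq O$, and that $O=Q$ if $A$ has type II.
\begin{enumerate}[label=(\alph*)]
\item $A$ is generated by elements that act quadratically on every abelian subgroup $E\leq O$ that is normal in $OA$. In type II, $[E,A,A]=1$.
\item Let $B\unlhd G^*$ with $B\leq O$ and $[B,O]\leq Z(B)$. Then some $h\in A\setminus O$ acts quadratically on $Z(B)$ and on every $C_{G^*}(B')\gen h$-chief factor of $B$. In type I we may also require $[B,h,h]\leq Z(B)$. In type II, $[B,A,A,A]=1$.
\end{enumerate}
\end{lemma}

\begin{proof}[\textbf{Proof}]
Let $A$ have type I. It is generated by elements acting quadratically on $K_\infty(P)$, and $E\leq K_\infty(P)$. This proves (a), and also (b) if $B\in\M_*(P;A)$. Otherwise there is $D\in\M(P;B)$ with $D\leq A$, $[Z(B),D,D]=[D',B]=1$ and $[B,D]\nleq Z(B)$. Then $D\nleq O$ and $[B,D,D]\leq B\cap D'\leq Z(B)$. Take $h\in D\setminus O$.

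Let $A$ have type II. Both $E$ and $B$ are generated by abelian normal subgroups of $Q$. So they lie in $K^\infty(Q)$ and normalize $A$. Thus $[B,A,A]\leq A'\leq Z(A)$. Since $[Z(A),E,E]=1$, the definition of $\M_*$ gives $[A,E]\leq Z(A)$, which proves (a).

Part (b) is clear if $A$ is abelian, so assume that $Z(A)\leq Q$. Let
$$B_0=\{b\in B\mid[b,B]\leq C_G(A)\}.$$
This is a subgroup normalized by $C_{G^*}(B')A$. It contains $[B,A,A]$, because $[A',B]\leq A'\leq Z(A)$. Also $[B_0',A]=1$ and $[Z(A),B_0,B_0]=1$. The definition of $\M_*$ gives $[A,B_0]\leq Z(A)$. So $A$ acts quadratically on both $B_0$ and $B/B_0$, and any $h\in A\setminus Q$ will do.
\end{proof}

Let $C$ be a critical subgroup of $Q$ \cite[Theorem 5.3.11]{Gor}. Thus $C$ is characteristic in $Q$, $C/Z(C)$ is elementary abelian, $[C,Q]\leq Z(C)=C_Q(C)$, and $C_G(C)$ is a $p$-group. By the three subgroups lemma, $[C',Q]=1$.

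\begin{lemma}\label{factors}
Every chief factor of $G$ in $Q$ is isomorphic to one in $C$, or to a composition factor of $\Hom(E,E')$, where $E$ and $E'$ are chief factors of $G$ in $C$ and $Z(C)$, respectively.
\end{lemma}

\begin{proof}[\textbf{Proof}]
Take a $G$-chief series $C=C_0>C_1>\cdots$ through $Z(C)$. Let $Q_j$ consist of the $x\in Q$ with $[C_i,x]\leq C_{i+j}$ for all $i$. These subgroups descend from $Q_1=Q$ to $Z(C)$. Commutation embeds $Q_j/Q_{j+1}$ in the sum of the modules $\Hom(C_i/C_{i+1},C_{i+j}/C_{i+j+1})$ with $C_{i+j}\leq Z(C)$.
\end{proof}

We next recall what we need about quadratic action. If $O_p(X)=1$ and a nontrivial element of $X$ acts quadratically on a faithful $kX$-module, then $X$ involves $SL_2(p)$ \cite[Section 3.8]{Gor}. Hence:
\begin{itemize}
\item[$(*)$] On a faithful module, a quadratic element centralizes every $p'$-subgroup $D$ that it normalizes, provided that $p\geq5$, or $D$ is abelian, or $|D|$ is odd.
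\end{itemize}

The next theorem is due to Chermak \cite{Ch1,Ch2}. For $p\geq5$ it is Thompson's theorem \cite{Tho}; see \cite{Tim}.

\begin{theoremn}\label{pairs}
Let $E$ be a faithful irreducible $kX$-module. Suppose that $X=\gen{A^X}$ for a $p$-subgroup $A\neq1$ with $[E,A,A]=0$.
\begin{enumerate}[label=(\roman*)]
\item Suppose that $X$ has a quasisimple normal subgroup $X_1$ with $C_X(X_1)=Z(X)$. Then either $X=X_1$ is of Lie type in characteristic $p$, or $p=|A|=3$ and one of the following holds:
\begin{itemize}
\item $X_1/Z(X_1)\cong U_n(2)$ with $n\geq5$;
\item $X$ is a double cover of $O_8^+(2)$, $G_2(4)$, $J_2$, $Suz$ or $Co_1$;
\item $X$ is the double cover of $A_n$ $(n\geq5$, $n\neq6)$ or of $Sp_6(2)$. Here $X/Z(X)$ is the rotation subgroup of the Weyl group of type $\mathsf A_{n-1}$ or $\mathsf E_7$, and the image of $A$ is generated by a product of two noncommuting reflections.
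\end{itemize}
\item Suppose that $X$ has no components. Then $p=|A|=3$, the group $F=F^*(X)$ is the product of $Z(X)$ and an extraspecial group of order $2^{2n+1}$, and $[F,A]\cong Q_8$. The group $X/F$ is $A_{2n+1}$, $A_{2n+2}$, $GU_n(2)$, $\Omega^\pm_{2n}(2)$ or $Sp_{2n}(2)$, with $F/Z(X)$ as its natural module.
\end{enumerate}
\end{theoremn}

\begin{remark}\label{rankone}
Suppose that $X$ in (i) has Lie rank one in characteristic $p$. As $X$ involves $SL_2(p)$, it is $SL_2(q)$ or a central quotient of $SU_3(q)$. For $SL_2(q)$, Steinberg's tensor product theorem shows that $E$ is a Galois twist of the natural module.

In the unitary case, a regular unipotent element lies in a subgroup $\Omega_3(q)$, which does not involve $SL_2(p)$, so it is not quadratic. The other nontrivial $p$-elements are central in their Sylow subgroups and are all conjugate.

In both cases, therefore, the quadratic elements of a Sylow $p$-subgroup $S$ are the elements of $Z(S)$. Moreover $[E,Z(S),Z(S)]=0$, and $Z(S)$ is a Sylow $p$-subgroup of a subgroup $SL_2(q)$.
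\end{remark}

We say that a subgroup $H$ of $p'$-index \emph{controls} $G$ if restriction $H^n(G)\to H^n(H)$ is an isomorphism for all $n\leq p-2$. The \emph{norm} of a group is the sum of its elements in the group ring.

\begin{lemma}\label{spectral}
\begin{enumerate}[label=(\alph*)]
\item If $G_1\unlhd G=G_1H$ and $H\cap G_1$ controls $G_1$, then $H$ controls $G$.
\item Let $S\in Syl_p(G)$, $O=O_p(G)$ and $B=N_G(S)$. Suppose that distinct conjugates of $S$ intersect in $O$. If the norm of $S/O$ annihilates every composition factor of an $\Fp[G/O]$-module $V$, then $V^B=V^G$. If $H^j(O)^B=H^j(O)^G$ for all $j\leq p-2$, then $B$ controls $G$.
\end{enumerate}
\end{lemma}

\begin{proof}[\textbf{Proof}]
A morphism of Lyndon--Hochschild--Serre spectral sequences that is an isomorphism on $E_2^{ij}$ for all $i$ and all $j\leq p-2$ gives an isomorphism in degrees at most $p-2$. This proves (a). In (b), the double coset formula shows that restriction from $G/O$ to $B/O$ is an isomorphism in positive degrees, with any coefficients. This gives the last statement of (b).

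By the five lemma, it is enough to prove the remaining statement for irreducible $V$. If $v\in V^B$, then $\tr_B^G(v)$ is $v$ plus a sum of norms, one for each nontrivial double coset $BxS$. So $v=\tr_B^G(v)\in V^G$.
\end{proof}

Now suppose that Theorem \ref{C} is false. Among all counterexamples, for either functor, choose $\F$ with $|P|$ minimal and then with the fewest morphisms. Fix $W$, $n\leq p-2$ and a class $\alpha\in H^n(N_\F(W(P)))\setminus H^n(\F)$. We refer to \cite{AKO} for fusion systems. The first reduction follows the method of Alperin and Gorenstein \cite{AG}; see also \cite{DGMP}.

\begin{lemma}\label{model}
There is a group $G$ with $\F=\F_P(G)$ and $C_G(O_p(G))\leq O_p(G)$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
Let $Q=O_p(\F)$. By the model theorem \cite[III.5.10]{AKO}, it is enough to show that $C_P(Q)\leq Q$. If not, there is $x\in C_P(Q)\setminus Q$ with $[x,P]\leq Q$.

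All centric radical subgroups now contain $Q$ properly. By Alperin's fusion theorem, there is a fully normalized $T>Q$ such that the restriction of $\alpha$ to $S=N_P(T)$ is not $N_\F(T)$-stable. Choose $T$ with $|S|$ maximal. Since $N_\F(T)\neq\F$, the class $\alpha|_S$ is not stable for $\mathcal E=N_{N_\F(T)}(W(S))$. In particular $S<P$.

As $x\in S$ and $C_S(W(S))\leq W(S)$, the group $T_1=QW(S)$ is larger than $Q$. Also $N_P(T_1)\geq N_P(S)>S$. Choose a morphism $\varphi:N_P(T_1)\to P$ with $\varphi(T_1)$ fully normalized. It is a composite of restrictions of automorphisms of fully normalized centric radical subgroups of order greater than $|S|$. By the choice of $T$, the map $\varphi$ preserves $\alpha$, and the restriction of $\alpha$ to $N_P(\varphi(T_1))$ is $N_\F(\varphi(T_1))$-stable. But $\varphi$ carries $\mathcal E$ into $N_\F(\varphi(T_1))$, a contradiction.
\end{proof}

We fix this group $G$ until the end of Section 5. Let $Q=O_p(G)$ and $\ov G=G/Q$, and let $C$ be a critical subgroup of $Q$. Since $W(P)$ is not normal in $G$, we may fix an obstruction $A$.

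\begin{lemma}\label{minimal}
\begin{enumerate}[label=(\alph*)]
\item The class $\alpha$ is stable for every proper subgroup of $G$ containing $P$. In particular, no proper subgroup controls $G$.
\item If $Q\leq G_1\unlhd G$ and $p$ divides $|G_1/Q|$, then $G=G_1P$.
\item $G=Q\gen{A^G}$.
\item If every chief factor of $G$ in $Z(C)$ is central, then some $h\in P\setminus Q$ acts quadratically on every chief factor of $G$ in $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}[\textbf{Proof}]
A proper subgroup containing $Q$ induces fewer automorphisms on $Q$ than $G$ does. So it satisfies Theorem \ref{C}, and (a) follows.

For (b), let $P_1=P\cap G_1$. By the Frattini argument and Sylow's theorem, every morphism of $\F$ is a composite of one induced by $G_1P$ and one induced by $N_G(P_1)$. The second group is proper, so the first is not.

For (c), suppose that $G_1=Q\gen{A^G}$ is proper, and let $P_1=P\cap G_1$. By Lemma \ref{exists}, one of $K^\infty(P_1)$ and $K_\infty(P_1)$ is not in $Q$. Its normalizer $H$ in $G$ is proper, $G=G_1H$, and $H\cap G_1$ controls $G_1$. By Lemma \ref{spectral}(a), this contradicts (a).

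For (d), take $h$ from Lemma \ref{action}(b) with $G^*=G$ and $B=C$. Here $O^p(G)$ centralizes $Z(C)$, so $C_G(C')\gen h$ is subnormal in $G$. By Clifford's theorem, $h$ is quadratic on every chief factor of $G$ in $C$. Now apply Lemma \ref{factors}.
\end{proof}

\section{The proof of Theorem \ref{C} for $p\geq5$}

We need two more lemmas on cohomology. We write $[V,D;m]$ for the $m$-fold commutator $[V,D,\dots,D]$.

\begin{lemma}\label{loewy}
Let $O=O_p(X)$, and let $D\leq X/O$ be elementary abelian of order at least $p^d$, where $d\geq1$. Suppose that $[V,D;d+1]=0$ for every chief factor $V$ of $X$ in $O$. Then the norm of $D$ annihilates every $X$-composition factor of $H^j(O)$ for $j\leq p-2$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
The cohomology ring of a chief factor $V$ is $\bigwedge(V^*)\otimes S(V^*)$, with generators in degrees $1$ and $2$. By the spectral sequences along a chief series, each composition factor $U$ of $H^j(O)$ occurs in a tensor product of at most $j$ duals of chief factors. So $[U,D;jd+1]=0$. The norm of $D$ lies in the $d(p-1)$-th power of the augmentation ideal, and $jd+1\leq d(p-1)$.
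\end{proof}

\begin{lemma}\label{hecke}
Let $S\in Syl_p(X)$ and $X_1\unlhd X=X_1S$. Suppose that $X_1/O_p(X_1)$ is a central product of quasisimple groups of Lie type in characteristic $p$. Let $B=N_{X_1}(S\cap X_1)$, and denote the parabolic subgroups of $X_1$ over $B$ by $X_J$, $J\subseteq I$. Suppose that $I$ is the union of $S$-invariant subsets $J_1,\dots,J_m$. Then a class in $H^j(S)$ that is stable for every $X_{J_i}S$ is stable for $X$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
Let $e_J$ be the endomorphism of $\Fp[X_1/B]$ that sends a coset of $B$ to the sum of all cosets of $B$ in the same coset of $X_J$. The endomorphism ring of this module is a $0$-Hecke algebra \cite{Nor}. In it, the $e_{\{s\}}$ are idempotents satisfying the braid relations, and $e_J$ is their product along a reduced word for the longest element of type $J$. Hence $e_I=(e_{J_1}\cdots e_{J_m})^r$ for large $r$.

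Now $X_1/B=X/BS$. If $J$ is $S$-invariant, then $e_J$ is an $X$-endomorphism. On $H^j(BS)=H^j(X,\Fp[X/BS])$ it induces transfer to $X_JS$ followed by restriction. As $|X_J:B|\equiv1\pmod p$, each $e_{J_i}$ fixes the given class. So $e_I$ fixes it, and it is restricted from $X$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{C} for $p\geq5$}]
\emph{Step 1: the structure of $\ov G$.}
Let $F=O_{p'}(\ov G)$, and take $h$ from Lemma \ref{action}(b) with $G^*=G$ and $B=C$. By $(*)$, the group $[F,h]$ centralizes the chief factors in $Z(C)$, and so it centralizes $C'$. By $(*)$ again, $[F,h]=[F,h,h]$ centralizes $C/Z(C)$. Thus $[F,h]=1$.

Let $G_1=QO^p(G)$. By Lemma \ref{minimal}(b), $\ov G_1$ centralizes $F$, so $F\leq Z(\ov G_1)$. Since $\ov h$ centralizes $F$, we have $F^*(\ov G)\neq F$. So $\ov G$ has components, and their orders are divisible by $p$. By Lemma \ref{minimal}(b), $\ov G_1$ is their central product, and $P$ permutes them transitively. Also $C_{\ov G}(E)\leq F$ for every noncentral chief factor $E$ in $Q$.

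Suppose that $x\in P\setminus Q$ is quadratic on such a factor $E$. Such elements exist by Lemmas \ref{action}(a) and \ref{minimal}(d). By $(*)$, $x$ normalizes every component. For each component $L$ with $[L,x]\neq1$, apply Theorem \ref{pairs}(i) to a nontrivial irreducible $L\gen{\ov x}$-constituent of $E\otimes k$. We see that $L$ has Lie type in characteristic $p$, and that $x$ induces an inner automorphism on it. So all components have Lie type in characteristic $p$, and $x\in G_1$.

Let $B=N_{G_1}(P\cap G_1)$. By Lemmas \ref{hecke} and \ref{minimal}(a), $P$ is transitive on the minimal parabolic subgroups of $G_1$ over $B$. A connected Dynkin diagram has no symmetry of order $p\geq5$. So every component has rank one.

\medskip\noindent\emph{Step 2: no $x\in P\setminus Q$ is quadratic on all chief factors of $G$ in $Q$.}
Suppose that $x$ is such an element. Then $x\in G_1$, and $x\notin O_p(M)$ for some minimal parabolic subgroup $M>B$ of $G_1$. Since the components have rank one, $x$ centralizes the chief factors of $M$ in $O_p(M)/Q$. It is quadratic on those in $Q$. By Lemma \ref{loewy} with $d=1$ and Lemma \ref{spectral}(b), $B$ controls $M$. Conjugating by $P$, we see that $B$ controls every minimal parabolic subgroup. So $B$ controls $G_1$ by Lemma \ref{hecke}, and $BP$ controls $G$ by Lemma \ref{spectral}(a). This contradicts Lemma \ref{minimal}(a).

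\medskip\noindent\emph{Step 3: the final contradiction.}
By Step 2 and Lemma \ref{minimal}(d), $Z(C)$ has a noncentral chief factor. The group $A$ is generated by elements quadratic on it, so $A\leq G_1$. By Lemma \ref{minimal}(c), $G=G_1$, and so $\ov G$ is quasisimple of rank one. By Remark \ref{rankone}, there is $G^*\geq QA$ such that $G^*/Q\cong SL_2(q)$ has Sylow $p$-subgroup $Z(\ov P)$.

Let $t$ be the central involution of $G^*/Q$. Let $C_+/Z(C)$ and $C_-/Z(C)$ be its eigenspaces on $C/Z(C)$. Then $t$ centralizes the derived groups $C_\pm'$. By Lemma \ref{action}(a) and Remark \ref{rankone}, the $G^*$-chief factors in $C_\pm'$ are trivial or natural, and hence trivial. Since $G^*/Q$ is perfect, $G^*$ centralizes $C_\pm'$. Lemma \ref{action}(b), applied to $C_+$ and to $C_-$, now shows that every $G^*$-chief factor in $C$ is trivial or natural.

Let $V$ be a chief factor of $G^*$ in $Q$. By Lemma \ref{factors}, $[V,Z(\ov P);3]=0$, and $|V|\leq p^3$ if $q=p$. If $q=p$, then Theorem \ref{A} applies to $G^*$ by Lemma \ref{action}(a), and it gives $[V,Z(\ov P);2]=0$. So Lemma \ref{loewy} applies to $G^*$, with $d=1$ if $q=p$ and $d=2$ if $q>p$.

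By Lemma \ref{spectral}(b), $H^j(Q)^{B\cap G^*}=H^j(Q)^{G^*}$ for $j\leq p-2$. As $G=\gen{B,G^*}$, we get $H^j(Q)^B=H^j(Q)^G$. So $B$ controls $G$ by Lemma \ref{spectral}(b), contrary to Lemma \ref{minimal}(a).
\end{proof}

\section{The proofs of Theorems \ref{B} and \ref{C} for $p=3$}

In this section $p=3$. We begin with some standard facts. Suppose that $O_3(X)=1$ and that a nontrivial Sylow $3$-subgroup of $X$ lies in a unique maximal subgroup, with core $\Phi$. A normal subgroup not contained in $\Phi$ supplements the Sylow subgroup, and so contains $O^3(X)$. By the Frattini argument, $\Phi$ is a $3'$-group. A maximal subgroup not containing $\Phi$ would then have $3'$-index, so $\Phi=\Phi(X)$. In particular $\Phi$ is nilpotent, and $O^3(X)/\Phi$ is the unique minimal normal subgroup of $X/\Phi$.

\begin{lemma}\label{list}
Let $X$ and $\Phi$ be as above. Let $E$ be a faithful irreducible $kX$-module, and suppose that $X$ is generated by elements acting quadratically on $E$. Then one of the following holds:
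\begin{enumerate}[label=(\alph*)]
\item $X\cong SL_2(q)$ or $SU_3(q)$, with $q$ a power of $3$;
\item $X\cong2.Sp_6(2)$, or $X\cong2.A_n$ where $n\geq5$ and either $n=9$ or $3\nmid n$;
\item $X$ is perfect and $\Phi$ is irreducible on $E$.
\end{enumerate}
In (b) and (c), every nontrivial subgroup acting quadratically has order $3$, and its image lies in a subgroup $A_4$ of $X/\Phi$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
A quadratic element cannot cyclically permute three direct summands. So $E$ is primitive. Hence abelian normal subgroups of $X$ are central and cyclic, and $O^3(X)$ is irreducible on $E$.

Suppose that $X$ is solvable. Then $F=O^3(X)$ is a nilpotent $3'$-group with $F=[F,X]$. It is a $2$-group by $(*)$. Its characteristic abelian subgroups are central in $X$ and cyclic, so it is extraspecial. Let $h\neq1$ be quadratic. If $[F,h]$ had a noncentral involution $v$, then $h$ would act nontrivially on the abelian group $\gen{v,v^h}Z(F)$, contrary to $(*)$. So $[F,h]\cong Q_8$.

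The $3$-group $X/F$ acts faithfully and irreducibly on $F/Z(F)$. If it were noncyclic, it would permute three summands of dimension at least $2$. Some quadratic $h$ would move them, and then $|[F/Z(F),h]|\geq16$. So $|X/F|=3$ and $X\cong SL_2(3)$.

Now suppose that $X$ is not solvable. By $(*)$, applied to $r$-subgroups with $r\geq5$, quadratic elements normalize the simple factors of $O^3(X)/\Phi$. So this group is simple, and $O^3(X)$ is perfect. Let $D\neq1$ act quadratically, and put $X_D=O^3(X)D$. Then $X_D=\gen{D^{X_D}}$, and either $O^3(X)$ is quasisimple or $X_D$ has no components. So Theorem \ref{pairs} applies to $X_D$.

We discard the cases in which $X/\Phi$ is generated by proper overgroups of a Sylow $3$-subgroup.
\begin{itemize}
\item In Lie rank at least $2$, use the parabolic subgroups.
\item If $O^3(X)/\Phi\cong U_n(2)$ with $n\geq4$, then $X/\Phi\leq PGU_n(2)$. Write $n=3a+b$ with $0\leq b<3$. Use the monomial subgroup and $(GU_3(2)\wr S_a)\times GU_b(2)$. The group they generate contains a transvection. It is transitive on nonzero isotropic vectors, since $GU_3(2)$ can replace three nonzero coordinates by one. So it is $GU_n(2)$.
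\item For $A_n$ with $3\mid n$ and $n\geq12$, write $n=9a+b$ with $0\leq b<9$. Use the even permutations in $S_3\wr S_{n/3}$ and in $(S_9\wr S_a)\times S_b$. They generate a group containing all $3$-cycles.
\item For five further groups, the following maximal subgroups have $3'$-index \cite{ATLAS}.
\end{itemize}
$$\begin{array}{c|cc}
O_8^+(2)&(3\times U_4(2)){:}2&3^4{:}2^3.S_4\\
G_2(4)&J_2&3.L_3(4){:}2\\
J_2&U_3(3)&3.PGL_2(9)\\
Suz&3.U_4(3).2&3^5{:}M_{11}\\
Co_1&3^6{:}2.M_{12}&3^{1+4}{:}Sp_4(3){:}2
\end{array}$$

In all remaining cases $X_D=O^3(X)$, for every $D$. So $X=O^3(X)$. Theorem \ref{pairs}(i) and Remark \ref{rankone} give (a) or (b). In (b), the required $A_4$ is the rotation group of a subsystem of type $\mathsf A_3$.

In the situation of Theorem \ref{pairs}(ii) we have $\Phi=F$. By Clifford theory, $E=E_1\otimes E_2$ projectively, with $\Phi$ irreducible on $E_1$ and scalar on $E_2$. A quadratic element is scalar on one of the two factors. As $D$ is not scalar on $E_1$ and $X=\gen{D^X}$, we get $\dim E_2=1$, which is (c). Since $[F,D]\cong Q_8$, the image of $D$ is generated by a $3$-cycle, or by a product of two noncommuting transvections. In the second case these two and a suitable third transvection generate $S_4$. So the image lies in a subgroup $A_4$.
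\end{proof}

\begin{lemma}\label{spin}
Let $L=A_9$ or $Sp_6(2)$, and let $H$ be generated by the proper overgroups of a Sylow $3$-subgroup of $L$. Let $E$ and $E'$ be faithful irreducible $k[2.L]$-modules, each admitting a nontrivial quadratic element. Then $H$ has no nonzero fixed vector on any nontrivial composition factor of $\Hom_k(E,E')$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
Regard $L$ as the rotation subgroup of the Weyl group of the root lattice $\Gamma$ of type $\mathsf A_8$ or $\mathsf E_7$. Let $M$ be the quotient of $\Gamma\otimes k$ by its radical, so that $\dim M=7$.

In the Clifford algebra of $\Gamma$, roots satisfy $ab+ba=(a,b)$ and $a^2=1$. They generate a group $\widetilde L$ containing $2.L$ with index $2$. For adjacent simple roots $a,b$, the element $ab$ has order $3$. By Theorem \ref{pairs}, it is quadratic on the $\widetilde L$-module induced from $E$. In characteristic $3$, this says that $ab+ba=-1$ on that module. The other Clifford relations among the simple roots hold in $\widetilde L$. So $E$ is an irreducible module for the even Clifford algebra of $\Gamma\otimes k$, and hence it is the spin module of $M$. The same holds for $E'$. Thus
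$$\Hom_k(E,E')\cong k\oplus M\oplus\textstyle\bigwedge^2M\oplus\bigwedge^3M.$$
The summands are irreducible for the Weyl subgroup $S_8$, by Peel's theorem on hook modules \cite{Peel}, since $3\nmid8$. They have odd dimension, so they are irreducible for $A_8$, and hence for $L$.

Let $\Sigma$ be a subsystem of type $3\mathsf A_2$ or $\mathsf E_6$, respectively. Its stabilizer in $L$ is proper and has $3'$-index, so we may assume that it lies in $H$. Let $v\in\bigwedge^jM$ be fixed by $H$, with $1\leq j\leq3$. Write $s_a$ for the reflection in $a\in\Sigma$. Then $v-vs_a$ is independent of $a$, and it is divisible by $a$ in the exterior algebra. Since $\Sigma$ spans a subspace of dimension at least $5$, it is zero. So $v\in\bigwedge^j(\Sigma^\perp)$.

For $\mathsf E_7$, the space $\Sigma^\perp$ is a line, and it is negated by $-s_a\in H$. For $\mathsf A_8$, it is the module $k^3/\gen{(1,1,1)}$, on which the stabilizer of $\Sigma$ induces $S_3$. Neither this module nor its exterior square has a nonzero fixed vector. So $v=0$.
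\end{proof}

We now return to the minimal counterexample $G$ and its obstruction $A$.

\begin{lemma}\label{quaternion}
Suppose that $A$ has type I or $|\ov A|=3$. Let $R$ be a $2$-subgroup of $\ov G$ with $|R/\Phi(R)|=4$, normalized but not centralized by $A$. Then $R\cong Q_8$, and $C_V(Z(R))=C_V(R)$ for every chief factor $V$ of $G$ in $Q$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
Let $G^*$ be the preimage of $R\ov A$, and let $O=O_3(G^*)=QC_A(R)$. Lemma \ref{action} applies to $G^*$. The group $X=G^*/O$ is $R\rtimes C_3$, with $R=[R,X]$, and it is generated by two conjugate elements of order $3$.

Consider the nontrivial irreducible $kX$-modules on which elements of order $3$ are quadratic. By \cite[Section 3.8]{Gor}, each has dimension $2$, and $X$ induces $SL_2(3)$ on it. Let $F$ be the intersection of $R$ with the kernels of all these modules. Then $\Phi(R)F/F$ is central in $X/F$. So $X/F$ is $C_3$ or $SL_2(3)$, as the Schur multiplier of $A_4$ has order $2$. We show that $F=1$.

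Let $B$ be a critical subgroup of $O$. By Lemma \ref{action}(a), $F$ centralizes the chief factors in $Z(B)$, and so it centralizes $B'$. By Lemma \ref{action}(b), some $h\in X$ of order $3$ is quadratic on every $F\gen h$-composition factor of $(B/Z(B))\otimes k$. The same is then true of every conjugate of $h$.

Let $U$ be an irreducible $F$-constituent of this module. If $h$ did not stabilize $U$, then the module induced from $U$ to $F\gen h$ would be a composition factor on which $h$ is not quadratic. So $U$ is $X$-stable. Since $H^2(X/F,k^\times)=0$, it extends to a $kX$-module $\widehat U$. The restriction of $\widehat U$ is the only irreducible $kF\gen h$-module over $U$. So $h$ is quadratic on $\widehat U$, and $F$ centralizes $U$ by the definition of $F$. Thus $F$ centralizes every chief factor in $B$, and $F=1$.

Hence $X\cong SL_2(3)$. By Lemma \ref{action}(a) and Theorem \ref{A}, every chief factor of $G^*$ in $O$ is trivial or natural. The result follows by coprime action.
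\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{C} for $p=3$}]
Here $\alpha\in H^1(P)=\Hom(P,\mathbb F_3)$. Steps 1 and 2 follow the classical transfer arguments of Hall, Wielandt and Glauberman; see \cite[Section 7]{Gl71}.

\medskip\noindent\emph{Step 1: a module with a fixed vector.}
After subtracting a $G$-stable class, we may assume that the transfer of $\alpha$ to $G$ is zero. Suppose that $\alpha|_Q=0$. The preimage of $N_{\ov G}(W(\ov P))$ is proper, and Theorem \ref{C} holds for $\ov G$. So $\alpha$ is $G$-stable, a contradiction.

Thus $\lambda=\alpha|_Q\neq0$, and $\tr_P^G(\lambda)=0$. In particular, $G$ does not fix $\lambda$. By Lemma \ref{minimal}(a), the stabilizer $H$ of $\lambda$ is the unique maximal subgroup containing $P$. Let $\Phi$ be its core, and set $L=G/\Phi$.

Let $V$ be an irreducible quotient of the module generated by $\lambda$, and let $v\neq0$ be the image of $\lambda$. Then $H$ fixes $v$ and $\tr_P^G(v)=0$. So $V$ is nontrivial, $C_G(v)=H$ and $C_G(V)=\Phi$. The dual $V^*$ is a chief factor of $G$ in $Q$.

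\medskip\noindent\emph{Step 2: no $h\in P\setminus Q$ is quadratic on $V$.}
Otherwise, let $D=\gen{h^G\cap P}$. Then $D$ is weakly closed in $P$ and $N_G(D)\leq H$. So $D\nleq H^x$ for $x\notin H$.

Join $P\cap H^x$ to $P$ by a chain of subgroups with successive indices $3$. At some stage a conjugate $h'$ of $h$ is adjoined, and the trace at that stage is $(h'-1)^2=0$. Hence $\tr_{P\cap H^x}^P(v^x)=0$. The double coset formula gives $v=\tr_H^G(v)\in V^G$, a contradiction.

By Lemma \ref{minimal}(d), $Z(C)$ therefore has noncentral chief factors. The centralizer of any noncentral chief factor lies in $\Phi$. By Lemmas \ref{action}(a) and \ref{minimal}(c), Lemma \ref{list} applies to every irreducible constituent over $k$ of a noncentral chief factor in $Z(C)$. In particular, $\ov G$ is perfect or $L\cong A_4$. In both cases $\ov G$ is generated by the conjugates of any nontrivial element of $\ov P$.

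\medskip\noindent\emph{Step 3: if $A$ has type I or $|\ov A|=3$, then $A$ centralizes every four-subgroup of $L$ that it normalizes.}
Suppose that a four-subgroup violates this. By coprime action, there is an $A$-invariant $2$-subgroup $R$ of $\ov G$ mapping onto it. Take $R$ minimal, so that $|R/\Phi(R)|=4$. By Lemma \ref{quaternion}, $R\cong Q_8$ and $C_V(Z(R))=C_V(R)$. But $Z(R)\leq\ov\Phi$ centralizes $V$, and $R$ does not.

\medskip\noindent\emph{Step 4: if $L\cong PSL_2(q)$ or $SU_3(q)$, with $q$ a power of $3$, then $[V,A;4]\neq0$.}
By Remark \ref{rankone}, $\ov A\leq Z(\ov P)$. Suppose that $|\ov A|=3$. By Step 3, its image lies in no subgroup $A_4$ of $L$. So $L\cong SU_3(q)$, and the image lies in a subgroup $SL_2(3)$. Choose a minimal $A$-invariant $2$-subgroup $R$ of $\ov G$ mapping onto its quaternion subgroup. By Lemma \ref{quaternion}, $R\cong Q_8$. The group $Z(R)$ centralizes $\ov A$, so it lies in $\ov H$ and fixes $v$. By the same lemma, $R$ fixes $v$. This is impossible, since $H/\Phi$ has a normal Sylow $3$-subgroup.

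So $\ov A$ is elementary abelian of order at least $9$. If $[V,A;4]=0$, then its norm annihilates $V$. Lemma \ref{spectral}(b), applied to $L$, then gives $v\in V^G$, a contradiction.

\medskip\noindent\emph{Step 5: $A$ does not have type II.}
Otherwise $A$ acts quadratically on $Z(C)$. Apply Lemma \ref{list} to a constituent of a noncentral chief factor in $Z(C)$. Cases (b) and (c) contradict Step 3, so case (a) holds. Now $[C,A;3]=1$ and $[Z(C),A;2]=1$ by Lemma \ref{action}. So $[V,A;4]=0$ by Lemma \ref{factors}, contrary to Step 4.

\medskip\noindent\emph{Step 6: $A$ does not have type I.}
Otherwise, by Lemma \ref{action}(b), some $h\in A\setminus Q$ is quadratic on every chief factor of $G$ in $C$. Choose an irreducible constituent $V_1$ of $V\otimes k$ with $V_1^H\neq0$. By Lemma \ref{factors} and Step 2, $V_1^*$ is a composition factor of $\Hom_k(E,E')$. Here $E$ and $E'$ are nontrivial irreducible constituents of chief factors in $C$ and $Z(C)$, respectively. Lemma \ref{list} applies to both.

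The $3'$-group $\ov\Phi$ centralizes $V$. So $V_1^*$ is a composition factor of $\Hom_{k\Phi}(E,E')$, and this space has dimension greater than $1$. In each case of Lemma \ref{list}, $\Phi$ acts by scalars or irreducibly. Hence case (c) holds for neither $E$ nor $E'$.

In case (a), $\ov A\leq Z(\ov P)$ acts quadratically on both modules, by Remark \ref{rankone}. So $[V,A;3]=0$, contrary to Step 4.

In case (b), Lemma \ref{spin} excludes $A_9$ and $Sp_6(2)$, since $V_1$ is a composition factor of $\Hom_k(E',E)$. So $L\cong A_n$ with $3\nmid n$. The group $A$ is generated by elements quadratic on $E'$. Its image in $L$ is therefore a $3$-group generated by $3$-cycles, whose supports are equal or disjoint. One of these supports and a fixed point of $A$ form an $A$-invariant set of four points. The four-group on this set is normalized but not centralized by $A$, contrary to Step 3.

Steps 5 and 6 contradict the existence of $A$. This proves Theorem \ref{C}, and with it Theorem \ref{B} and Corollary \ref{D}.
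\end{proof}

\section{The proof of Theorem \ref{E}}

\begin{proof}[\textbf{Proof of Theorem \ref{E}}]
Take $P$ to be the upper unitriangular group. For $1\leq i\leq p$, let $L_i\cong SL_2(p)$ act on the coordinates $i$ and $i+1$. The groups $PL_i$ generate $SL_{p+1}(p)$, so $W$ is not normal in some $G=PL_i$. Then $N_G(W)\leq B=N_G(P)$. It is enough to show that restriction $H^{p-1}(G)\to H^{p-1}(B)$ is not surjective.

Let $Q=O_p(G)$. An element $x\in Q$ has leading block of size $i+1$ and trailing block of size $p+2-i$ of the forms
$$\begin{pmatrix}a(x)&m(x)\\0&I_2\end{pmatrix},\qquad\begin{pmatrix}I_2&m'(x)\\0&d(x)\end{pmatrix},$$
with $a(x)$ and $d(x)$ unitriangular. For $v\in N=\Fp^2$, let $v^*$ be the row vector $\det(\,\cdot\,,v)$. Then
$$x\mapsto m(x)v\qquad\text{and}\qquad x\mapsto v^*m'(x)d(x)^{-1}$$
are $1$-cocycles, with values in unipotent $Q$-modules of dimensions $i-1$ and $p-i$.

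Take the cup product of $i-1$ cocycles of the first kind and $p-i$ of the second kind, and apply the determinants of the two modules. This gives an $L_i$-homomorphism
$$\psi:N^{\otimes(p-1)}\to H^{p-1}(Q).$$
Let $e$ be the second basis vector of $N$. The root subgroups in the positions $(j,i+1)$ with $j<i$ and $(i,j)$ with $j>i+1$ generate an elementary abelian subgroup of rank $p-1$. On it, $\psi(e^{\otimes(p-1)})$ restricts to $\pm(i-1)!\,(p-i)!$ times the product of the $p-1$ coordinate classes of degree one. This is nonzero.

The vector $e^{\otimes(p-1)}$ generates a copy of the irreducible module $S^{p-1}N$. So this module embeds in $H^{p-1}(Q)$. It is free for $P/Q$, and its $P$-fixed line is fixed by $B$ but not by $G$. Hence a nonzero vector of that line is the restriction of a class transferred from $Q$ to $B$. That class is not restricted from $G$.
\end{proof}

\end{document}
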